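# Uniform Weyl laws and the exact remainder in spectral accumulation

Claude

*Autonomous unpublished manuscript*

**Abstract.** When a closed manifold degenerates to a manifold with cusps, its eigenvalues accumulate. Ji–Zworski and Judge found the rate of accumulation at fixed energy, up to a bounded remainder. We prove a counting formula that is uniform in both the energy and the degeneration parameter, with optimal remainder. For closed hyperbolic surfaces of genus $g$ we obtain the remainder $O(gT/\log T)$ with an absolute constant and no assumption on the systole. We also compute the bounded remainder in Judge's theorem in terms of two scattering matrices.

## 1. Introduction

### Setting

Let $N$ be a closed manifold of dimension $n=d+1\ge2$. Let $(M,h)$ be a closed connected $d$-manifold with Laplace eigenvalues $0=\mu_0<\mu_1\le\cdots$. Fix an embedded neck $I\times M\subset N$, where $I$ is a compact interval with $0$ in its interior. Let $\rho$ be smooth, positive and positively homogeneous of degree one on $\mathbb R^2\setminus\{0\}$. Following Judge [Ju], consider metrics $g_\epsilon$, $0<\epsilon\le1$, with
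$$g_\epsilon|_{I\times M}=\rho(\epsilon,t)^{2a}dt^2+\rho(\epsilon,t)^{2b}h,\qquad b>0 .$$
Let $K$ be the closure of the complement of the neck. We assume that $g_\epsilon|_K$ stays in a $C^\infty$-compact set of Riemannian metrics. For bounded energies, $C^0$-compactness suffices.

Let $\mathcal N_\epsilon(\lambda)$ count the eigenvalues of $\Delta_{g_\epsilon}$ in $[0,\lambda^2]$. Let $\omega_n$ be $(2\pi)^{-n}$ times the volume of the unit $n$-ball, and put
$$c_\pm=\rho(0,\pm1),\quad \tau_\pm=\Big(\frac{bdc_\pm}2\Big)^2,\quad k_\pm(\lambda)=(\lambda^2-\tau_\pm)_+^{1/2},\quad \beta(\lambda)=\frac1\pi\sum_\pm\frac{k_\pm(\lambda)}{c_\pm}.$$

### Previous results

Judge's counting theorem [Ju] says that, for $a=-1$,
$$\mathcal N_\epsilon(\lambda)=\beta(\lambda)\log(1/\epsilon)+O_\lambda(1).\tag{1}$$
(The prefactor $c_\pm$ printed there should be $c_\pm^{-1}$; see (6) below.) For hyperbolic surfaces, (1) is due to Ji and Zworski [JZ]. Chavel and Dodziuk [CD] treated hyperbolic 3-manifolds. Huntley, Jorgenson and Lundelius [HJL] treated weighted counts and noncompact surfaces. These are fixed-energy results.

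At high energy, the best known Weyl remainder on a fixed closed hyperbolic surface $X$ is $O_X(T/\log T)$, due to Hejhal, Randol and Bérard [He, Ra, Bé]. The uniform results I know of are:

- Monk's Weyl law for surfaces that are typical in large genus [Mo];
- the local upper bounds of Lipnowski and Wright, which depend on the systole [LW];
- Stan's Weyl law for Dirac operators whose spectrum does not accumulate [St].

For cylindrical necks, the fine structure of the accumulating spectrum is described in [HMM, Gr]. For pinching hyperbolic surfaces, Schulze [Sc] proved convergence of approximate scattering data away from the continuous spectrum.

### New results

**Theorem 1.** Let $a\in\mathbb R$ and $b>0$. Uniformly for $0<\epsilon\le1$ and $\lambda\ge0$,
$$\mathcal N_\epsilon(\lambda)=\omega_n\operatorname{Vol}(K,g_\epsilon)\lambda^n+Z_\epsilon(\lambda)+\frac1\pi\sum_{j\ge1}\int_I(\lambda^2-\mu_j\rho^{-2b})_+^{1/2}\rho^a\,dt+O\big((1+\lambda)^d\big).\tag{2}$$
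Here $Z_\epsilon(\lambda)=\beta(\lambda)\log(1/\epsilon)$ if $a=-1$, and $Z_\epsilon(\lambda)=\frac\lambda\pi\int_I\rho^a\,dt$ otherwise. For $a=-1$ this reduces to
$$\mathcal N_\epsilon(\lambda)=\omega_n\operatorname{Vol}(N,g_\epsilon)\lambda^n+\beta(\lambda)\log_+\frac1{\epsilon(1+\lambda)^{1/b}}+O\big((1+\lambda)^d\big).\tag{3}$$
For every $(a,b)$ the order of the remainder is optimal.

This contains (1). It also covers the overcomplete case $a<-1$, for which [Ju] has no counting result. At fixed energy it gives
$$\mathcal N_\epsilon(\lambda)=\frac\lambda\pi\,\epsilon^{a+1}\int_{\mathbb R}\rho(1,u)^a\,du+O_\lambda(1)\qquad(a<-1).$$

For hyperbolic surfaces we gain a logarithm, uniformly over all moduli spaces. Let $\operatorname{Cl}_2(\theta)=\sum_{j\ge1}j^{-2}\sin j\theta$ be Clausen's function.

**Theorem 2.** There is an absolute constant $C$ with the following property. Let $X$ be any closed connected oriented hyperbolic surface, of genus $g$. Let $\mathcal S$ be its set of unoriented primitive closed geodesics of length $\ell_\gamma\le2\operatorname{arsinh}1$. Let $\mathcal N_X(T)$ count the eigenvalues in $[0,\frac14+T^2]$. Then for all $T\ge0$,
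$$\Big|\mathcal N_X(T)-(g-1)T^2-\frac2\pi\sum_{\gamma\in\mathcal S}\frac{\operatorname{Cl}_2(\ell_\gamma T)}{\ell_\gamma}\Big|\le Cg\,\frac{T+2}{\log(T+2)}.$$

Since $\operatorname{Cl}_2(\theta)=\theta\log(e/\theta)+O(\theta^3)$, fixing $T$ recovers the Ji–Zworski theorem. Fixing $X$ recovers the Hejhal–Randol–Bérard theorem. In the transition regime $\ell_\gamma=1/T$ the Clausen term has order $T$, so it exceeds the remainder. Up to $O(1)$ per geodesic, it agrees with the series used at fixed energy in [HJL].

The main term is continuous in $T$. Hence, for $T\ge2$, the multiplicity of $\frac14+T^2$ is $O(gT/\log T)$ on every closed hyperbolic surface, with an absolute constant.

Finally we identify the $O_\lambda(1)$ in (1). Let $a=-1$ and suppose that $g_\epsilon\to g_0$ on $K$. Then $N^0=N\setminus(\{0\}\times M)$, with the metric $g_0$, has two cusps. Fix $\lambda_0>0$ such that $\lambda_0^2>\max\tau_\pm$ and $\lambda_0^2$ is not an $L^2$-eigenvalue of $\Delta_{g_0}$.

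Let $S$ be the scattering matrix of $N^0$ at $\lambda_0$. Let $\Sigma$ be that of the constant mode on the model neck $\mathbb R\times M$ with $\epsilon=1$. Both are $2\times2$ unitary matrices, defined in §5. Put
$$U=E\Sigma ES,\qquad E=\operatorname{diag}\big(\epsilon^{-ik_\pm(\lambda)/c_\pm}\big).$$
Let $\Theta(U)$ be the sum of the arguments, taken in $[0,2\pi)$, of the eigenvalues of $U$.

**Theorem 3.** There is $\xi\in\mathbb R$, with $e^{2\pi i\xi}=\det(\Sigma S)$, such that the following holds. Given $\delta>0$, if $\epsilon$ and $|\lambda-\lambda_0|$ are small enough and $\operatorname{dist}(1,\operatorname{spec}U)\ge\delta$, then exactly
$$\mathcal N_\epsilon(\lambda)=\beta(\lambda)\log(1/\epsilon)+\xi+1-\frac{\Theta(U)}{2\pi}.\tag{4}$$
Moreover, with no condition on $U$,
$$\limsup_{\epsilon\to0}\big|\mathcal N_\epsilon(\lambda_0)-\beta(\lambda_0)\log(1/\epsilon)-\xi\big|\le1 .$$

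Below, $c$ and $C$ denote positive constants independent of $\epsilon$ and $\lambda$. Auxiliary notation is local to each section.

## 2. One-dimensional counting

For a compact interval $J$, let $\nu(Q;J)$ be the number of negative Dirichlet eigenvalues of $-\partial_x^2-Q$ on $J$. We use these classical facts.

- $\nu$ is monotone in $Q$. It equals the number of interior zeros of a nonzero solution of $v''+Qv=0$ that vanishes at one endpoint.
- Cutting $J$ at a point, changing the boundary conditions, or including the eigenvalue $0$ changes the count by at most an absolute constant.
- Bargmann's bound [Ba]: $\nu(Q;J)\le\int_J|x-x_0|\,Q_+\,dx$ for either endpoint $x_0$.

The first lemma is the standard Liouville–Prüfer estimate.

**Lemma 4.** If $Q>0$ is $C^2$ and $r$ is continuous, then
$$\Big|\nu(Q+r;J)-\frac1\pi\int_J\sqrt Q\Big|\le C+C\int_J\Big(\frac{|r|}{Q^{1/2}}+\frac{|Q''|}{Q^{3/2}}+\frac{Q'^2}{Q^{5/2}}\Big).$$

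*Proof.* Put $s=\int\sqrt Q\,dx$ and $w=Q^{1/4}v$. The equation $v''+(Q+r)v=0$ becomes $w_{ss}+(1+\psi)w=0$, where
$$\psi=\frac rQ-\frac{Q''}{4Q^2}+\frac{5Q'^2}{16Q^3}.$$
The angle defined by $\tan\theta=w/w_s$ satisfies $\theta_s=1+\psi\sin^2\theta$. Zeros of $w$ are crossings of $\pi\mathbb Z$ by $\theta$, and all crossings are upward. Integrating in $s$ gives the claim. ∎

The next lemma needs no hypothesis on turning points.

**Lemma 5.** For every real polynomial $P$ of degree at most $D$ and every $J$,
$$\Big|\nu(P;J)-\frac1\pi\int_J\sqrt{P_+}\Big|\le C_D .$$

*Proof.* Constant $P$ is trivial. Otherwise write $P=p\prod(x-z_i)$. Cut $J$ at the points $\operatorname{Re}z_i$ and at the midpoints between consecutive ones. This gives $O(D)$ pieces, and $P$ does not change sign on any of them. Pieces with $P\le0$ contribute nothing.

On any other piece, let $x_0$ be the nearest of the points $\operatorname{Re}z_i$, and use $y=|x-x_0|$ as coordinate. Then $y\le|x-z_i|$ for all $i$. With $\Pi(y)=|p|\prod(y+|x_0-z_i|)$ it follows that
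$$3^{-D}\Pi(y)\le P(x)\le\Pi(y),\qquad |P'|\le DP/y,\qquad |P''|\le D^2P/y^2 .$$
Define $y_0>0$ by $y_0^2\Pi(y_0)=1$. On $y\le y_0$ we have $P\le y_0^{-2}$, so the count and the integral are both at most $1$. On $y\ge y_0$ we have $P\ge3^{-D}y_0^{-2}$. The integral in Lemma 4 is then at most $C_D\int_{y_0}^\infty y_0y^{-2}dy=C_D$. ∎

## 3. Proof of Theorem 1

We use the sharp Weyl law in the following form. It is due to Hörmander [Hö] for closed manifolds, and to Seeley, Pham The Lai and Ivrii [Se, Ph, Iv] for manifolds with boundary.

**(W)** On a compact Riemannian $p$-manifold with empty or smooth boundary, with Dirichlet or Neumann conditions, the number of eigenvalues $\le\lambda^2$ is $\omega_p\operatorname{Vol}\cdot\lambda^p+O((1+\lambda)^{p-1})$. The constant is uniform over $C^\infty$-compact sets of metrics.

Apply Dirichlet–Neumann bracketing along $\partial K$, and apply (W) to $K$. It remains to count the Dirichlet and Neumann eigenvalues of the neck.

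### 3.1. Coordinates

Put $x=\int_0^tdt'/\rho(\epsilon,t')$. This depends only on $t/\epsilon$, and $\rho=\epsilon R(x)$ for a fixed function $R$ on $\mathbb R$. Let $\sigma=R'/R=\partial_t\rho$. The operator $\partial_x=\rho\,\partial_t$ preserves homogeneity of degree zero, so $\sigma$ and all its derivatives are bounded.

Taylor expansion of $\rho$ at $(0,\pm1)$ gives, as $x\to\pm\infty$,
$$R\asymp e^{c_\pm|x|},\qquad \sigma=\pm c_\pm+O(e^{-c|x|}),\qquad \sigma'=O(e^{-c|x|}).\tag{5}$$
It also gives $|x|=c_\pm^{-1}\log|t/\epsilon|+\text{const}_\pm+O(e^{-c|x|})$. Thus $I$ corresponds to an interval $J_\epsilon=[-X_-,X_+]$ with
$$X_\pm=c_\pm^{-1}\log(1/\epsilon)+O(1).\tag{6}$$

Set $\kappa=a+1$ and $m=(bd-\kappa)/2$. On the mode belonging to an eigenvalue $\mu$ of $M$, the quadratic form of $\Delta-\lambda^2$ is
$$\int\rho^{2m}\big(|u'|^2-Q_\mu|u|^2\big)dx,\qquad Q_\mu=\rho^{2\kappa}(\lambda^2-\mu\rho^{-2b}).$$
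With $v=\rho^mu$ and $q=m\sigma'+m^2\sigma^2$, it equals
$$\int\big(|v'|^2+(q-Q_\mu)|v|^2\big)dx-\big[m\sigma|v|^2\big],\tag{7}$$
where the bracket is the difference of the endpoint values. So on any interval $J$, with either boundary condition, this mode contributes $\nu(Q_\mu-q;J)+O(1)$ eigenvalues. The function $q$ is bounded. The $j$-th integral in (2) equals $\int_{J_\epsilon}(Q_{\mu_j})_+^{1/2}dx$.

### 3.2. The constant mode

We treat the two halves $\pm x\ge0$ of $J_\epsilon$ separately.

*Case $\kappa=0$.* By (5), $Q_0-q=\Lambda+r$ with $\Lambda=\lambda^2-\tau_\pm$ and $r=O(e^{-c|x|})$. If $\Lambda\le0$, Bargmann's bound gives the count $O(1)$.

If $\Lambda>0$, then on $|x|\le\Lambda^{-1/2}$ Bargmann's bound gives $O(1)$, and $\int\sqrt\Lambda\,dx\le1$. On the rest, Lemma 4 applies, and $\int|r|\Lambda^{-1/2}\le\int|x||r|\le C$. So the count is $k_\pm(\lambda)X_\pm/\pi+O(1)$. By (6), the two halves together give $Z_\epsilon(\lambda)+O(1+\lambda)$.

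*Case $\kappa\ne0$.* Here $\sqrt{Q_0}\asymp p(x):=\lambda\epsilon^\kappa e^{\kappa c_\pm|x|}$, a monotone exponential. On the interval where $p\ge1$, the error in Lemma 4 is at most $C+C\int p^{-1}\le C$.

On the interval $J'$ where $p\le1$ we have $\int\sqrt{Q_0}\le C$. Since $q\ge m\sigma'$,
$$Q_0-q\le Cp^2+Ce^{-c|x|}\le Ce^{-c\operatorname{dist}(x,\partial J')}.$$
Bargmann's bound on each half of $J'$ gives the count $O(1)$. The total is therefore $Z_\epsilon(\lambda)+O(1)$.

### 3.3. The nonconstant modes

Cut $J_\epsilon$ at the integers into blocks. By bracketing, it suffices to treat each block with Dirichlet or Neumann conditions and then to sum the errors. For a block $J$ put
$$\rho_J=\max_J\rho,\qquad A=\lambda\rho_J^\kappa,\qquad B=\lambda\rho_J^b,\qquad \delta=\frac2{5(1+|\kappa|/b)} .$$
If $\mu>B^2$, then $Q_\mu<0$ on $J$, and the mode contributes to neither the count nor the integral. So only *active* blocks, those with $B^2\ge\mu_1$, matter.

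**Claim.** On an active block, the nonconstant modes contribute
$$\frac1\pi\sum_{j\ge1}\int_J(Q_{\mu_j})_+^{1/2}dx+O\big(B^d+B^{d-1}A^\delta\big).$$

*Proof.* There are $O(B^d)$ modes with $\mu\le B^2$. For such a mode put $y=\sqrt\mu/B\in(0,1]$ and $w=\rho/\rho_J$. Then
$$Q_\mu=A^2w^{2\kappa-2b}(w^b+y)(w^b-y).$$
We have $c\le w\le1$, and each derivative of $w$ is uniformly bounded. If $A\le1$, each mode contributes $O(1)$ to both the count and the integral, and the claim follows.

Suppose $A>1$. Put $\eta=A^{-\delta}$ and divide $J$ into $\lceil1/\eta\rceil$ equal cells. Call a cell *critical* for a mode if $|w^b-y|\le\eta$ somewhere on it.

A given cell is critical only when $\sqrt\mu$ lies in a subinterval of $[0,B]$ of length $O(B\eta)$. By (W) on $M$, this happens for $O(B^d\eta+B^{d-1})$ modes. So there are $O(B^d+B^{d-1}A^\delta)$ critical pairs (cell, mode).

For each mode, cut $J$ into its critical cells and the complementary intervals. The total number of pieces, over all modes, is $O(B^d+B^{d-1}A^\delta)$. It suffices to show that each piece produces an error $O(1)$.

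On a critical cell, let $P$ be a Taylor polynomial of $Q_\mu$ of the fixed degree $D=\lceil2/\delta\rceil$. Then $|Q_\mu-P|\le CA^2\eta^D\le C$. Hence
$$P-C\le Q_\mu-q\le P+C.$$
Apply Lemma 5 to $P\pm C$ and use $|\sqrt{s_+}-\sqrt{s'_+}|\le\sqrt{|s-s'|}$. The error is $O(1)$.

On a complementary interval there are two possibilities. If $Q_\mu<0$ throughout, the count is $O(1)$ and the integral vanishes. Otherwise $Q_\mu\ge cA^2\eta$ throughout, and the error in Lemma 4 is at most $C+CA^{-1}\eta^{-5/2}$. This is bounded because $\delta\le2/5$. ∎

By (5) and (6), the numbers $\rho_J$ decay geometrically, up to constant factors, away from the ends of $J_\epsilon$. Hence $\sum_JB^d\le C\lambda^d$.

An active block has $\rho_J\ge c\lambda^{-1/b}$. So active blocks exist only if $\lambda\ge c$, and there are $O(\log(2+\lambda))$ of them. On each, $A\le C\lambda^{1+|\kappa|/b}$. Therefore
$$\sum_{J\text{ active}}B^{d-1}A^\delta\le C\lambda^{d-3/5}\log(2+\lambda)\le C\lambda^d.$$
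This proves (2).

### 3.4. The closed form (3)

Let $a=-1$. For $\lambda\le1$, both (2) and (3) read $\beta(\lambda)\log(1/\epsilon)+O(1)$. So let $\lambda\ge1$. The sum in (2), with its factor $1/\pi$, is $\lambda\int_{J_\epsilon}F(\lambda\rho^b)\,dx$, where
$$F(s)=\frac1\pi\sum_{j\ge1}\Big(1-\frac{\mu_j}{s^2}\Big)_+^{1/2}=\omega_n\operatorname{Vol}(M)s^d-\frac1\pi\mathbf 1_{s\ge1}+r(s).$$
The last equality defines $r$. We bound $r$ in three cases.

- For $s<1$ we have $r=O(s^d)$, since $F$ is bounded there and vanishes near $0$.
- For $s\ge1$ and $d\ge2$, (W) and partial summation give $r=O(s^{d-1})$.
- For $s\ge1$ and $d=1$, $M$ is a circle and $r=O(s^{-1/2})$. Indeed, Poisson summation and the Bessel bound $J_1(z)=O(z^{-1/2})$ give
$$\sum_{j\in\mathbb Z}\Big(1-\frac{j^2}{y^2}\Big)_+^{1/2}=\frac{\pi y}2+\sum_{l\ge1}\frac{J_1(2\pi ly)}l=\frac{\pi y}2+O(y^{-1/2}).$$

Since $\rho\asymp e^{-c_\pm(X_\pm-|x|)}$, these bounds give $\lambda\int|r(\lambda\rho^b)|\,dx=O(\lambda^d)$. The first term of $F$ gives $\omega_n\lambda^n$ times the volume of the neck. The second gives
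$$-\frac\lambda\pi\Big(\frac1{c_+}+\frac1{c_-}\Big)\min\Big\{\log\frac1\epsilon,\ \frac{\log(1+\lambda)}b\Big\}+O(\lambda).$$
The factor in front of the minimum is $-\beta(\lambda)+O(1/\lambda)$. Adding $Z_\epsilon(\lambda)$ proves (3).

### 3.5. Optimality

Write the metric of the unit sphere $S^n$ as $d\theta^2+\sin^2\theta\,g_{S^d}$. Choose the family so that $K$ contains, for all $\epsilon$, an isometric copy of the band $\{\sin\theta>1/10\}$.

Let $V_l$ be the space of spherical harmonics of degree $l$ whose expansion on $S^d$ involves only degrees $j\in[l/2,l]$. Then $\dim V_l\ge cl^d$, and the eigenvalue is $\lambda_l^2=l(l+d)$. Where $\sin\theta\le1/4$, and for $l\ge d$,
$$\frac{j(j+d-1)}{\sin^2\theta}-\lambda_l^2\ge2l^2.$$
Agmon's estimate therefore gives $\|u\|_{H^1(\sin\theta\le1/5)}\le Ce^{-cl}\|u\|$ for $u\in V_l$.

Multiplying by a fixed cutoff, we obtain a space of functions on $N$, of dimension at least $cl^d$, on which $\|(\Delta_{g_\epsilon}-\lambda_l^2)u\|\le Ce^{-cl}\|u\|$. So $\mathcal N_\epsilon$ increases by at least $cl^d$ across an interval of length $Ce^{-cl}$ about $\lambda_l$.

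The main term of (2) varies across this interval by at most $C(l/\epsilon)^Ce^{-cl/2}$. Hence, for some $c'>0$, the remainder has size at least $c'l^d$ at one of the endpoints. This holds for all large $l$ and all $\epsilon\in[e^{-c'l},1]$. Theorem 1 is proved. ∎

## 4. Proof of Theorem 2

All constants in this section are absolute. We use three standard results from [Bu].

**Collars** (Theorems 4.1.1 and 4.1.6). We have $|\mathcal S|\le3g-3$. The geodesics $\gamma\in\mathcal S$ have disjoint collars with metric $ds^2+f^2d\theta^2$, where $f=\ell_\gamma\cosh s$ and $\theta\in\mathbb R/\mathbb Z$. On the boundary of a collar, $f\ge2$. The injectivity radius is at least $\operatorname{arsinh}(f/2)$ in the collars and at least $\operatorname{arsinh}1$ elsewhere.

**Geodesic count** (Lemma 6.6.4). At most $(g-1)e^{L+6}$ oriented closed geodesics of length $\le L$ are not iterates of elements of $\mathcal S$.

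**Selberg's trace formula** (Chapter 9). Write the eigenvalues as $\frac14+r_j^2$. If $\hat h\in C_c^\infty(\mathbb R)$ is even and $h(z)=\int\hat h(t)e^{izt}dt$, then
$$\sum_jh(r_j)=(g-1)\int_{\mathbb R}h(s)\,s\tanh(\pi s)\,ds+\sum_\gamma\sum_{j\ge1}\frac{\ell_\gamma\,\hat h(j\ell_\gamma)}{\sinh(j\ell_\gamma/2)}.$$
Here $\gamma$ runs over the unoriented primitive closed geodesics.

Put
$$P(r)=(g-1)r|r|+\frac2\pi\sum_{\gamma\in\mathcal S}\frac{\operatorname{Cl}_2(\ell_\gamma r)}{\ell_\gamma},$$
and let $\mathcal E$ be the odd extension of $\mathcal N_X-P$ from the positive half-line.

The usual Tauberian argument is not uniform here, because $P'$ contains the unbounded terms $\log(1/\ell_\gamma)$. We first show that the counting function stays almost monotone after these terms are subtracted.

### Step 1. Almost monotonicity

Let $T\ge T_0$, a large absolute constant, and put $w=T^{-3}$. Let $Z$ be the union of the cylinders $\{f\le w\}$ around the geodesics with $\ell_\gamma<w$. Their total length is
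$$H=\sum_{\ell_\gamma<w}2\operatorname{arcosh}(w/\ell_\gamma).$$
Let $Y$ be the closure of $X\setminus Z$. Let $G(r)$ count the Dirichlet eigenvalues of $Y$ that are at most $\frac14+r^2$. We claim that
$$G(r)-Cg\le\mathcal N_X(r)-\frac{Hr}\pi\le G\Big(r+\frac1T\Big)+Cg\qquad(0\le r\le2T).\tag{8}$$

On $Z$, the nonconstant modes have eigenvalues at least $4\pi^2/w^2$, so they do not contribute. The constant mode satisfies $-v''+\frac14\operatorname{sech}^2(s)\,v=r^2v$. By the case $\kappa=0$ of §3.2, the Dirichlet and Neumann counts of $Z$ are both $Hr/\pi+O(g)$. By bracketing, it remains to bound the Neumann count of $Y$ by $G(r+1/T)+Cg$.

Let $\Lambda=\frac14+r^2$. Take $u$ in the span of the Neumann eigenfunctions of $Y$ with eigenvalue $\le\Lambda$, and require that $u$ have mean zero on each boundary circle. This imposes at most $6g-6$ linear conditions.

On the annuli of width one in $Y$ adjacent to $\partial Y$, write $u=u_0+u_\perp$, where $u_0$ is the mean over circles. On these annuli $f\le ew$, so the $L^2$-norm of $u_\perp$ over them is at most $w\|\nabla u\|$. Define
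$$\tilde u=u_0+\operatorname{dist}(\cdot,\partial Y)\,u_\perp$$
on the annuli, and $\tilde u=u$ elsewhere. Then $\tilde u\in H_0^1(Y)$. Orthogonality of the modes gives
$$\|\tilde u\|^2\ge(1-w^2\Lambda)\|u\|^2,\qquad\|\nabla\tilde u\|\le(1+w)\|\nabla u\|.$$
So $u\mapsto\tilde u$ is injective, and the Rayleigh quotient of $\tilde u$ is at most $\Lambda(1+Cw)$. For large $T_0$ this is at most $\frac14+(r+1/T)^2$. The min–max principle now gives (8).

### Step 2. Two auxiliary bounds

First,
$$G(3T)\le CgT^6.\tag{9}$$
Indeed, the injectivity radius of $X$ is at least $w/3$ on $Y$. A maximal $(w/10)$-separated subset of $Y$ gives a cover of $Y$ by $O(g/w^2)$ embedded discs of radius $w/10$, with bounded overlap. If $u\in H^1_0(Y)$, extended by zero, has mean zero on each disc, then $\|u\|^2\le Cw^2\|\nabla u\|^2$. Since $Cw^2(\frac14+9T^2)<1$, (9) follows.

Second, $P_0(r)=P(r)-Hr/\pi$ satisfies
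$$|P_0(r)-P_0(r')|\le Cg\,(T|r-r'|+1)\qquad(r,r'\in[0,2T]).\tag{10}$$
To see this, use $\operatorname{Cl}_2'(\theta)=-\log|2\sin(\theta/2)|$ and put $\delta=|r-r'|$.

- A geodesic with $\ell_\gamma\ge w$ contributes at most $C\delta\log\big(2+\frac1{\ell_\gamma\delta}\big)\le C(\delta\log T+1)$.
- For a geodesic with $\ell_\gamma<w$, its term in $P$ minus its share of $Hr/\pi$ has derivative $-\frac2\pi\log(wr)+O(1)$. It also contributes at most $C(\delta\log T+1)$.
- The term $(g-1)r^2$ contributes at most $4gT\delta$.

By (8)–(10), $|\mathcal E|\le CgT^6$ on $[0,2T]$. Since $T\ge T_0$ is arbitrary,
$$|\mathcal E(r)|\le Cg(1+|r|)^6\quad\text{for all }r,\qquad\text{and}\qquad\mathcal N_X(0)\le Cg.\tag{11}$$
In particular, the theorem holds for bounded $T$.

### Step 3. The smoothed count

Fix an even Schwartz function $\phi\ge0$ with $\int\phi=1$ whose Fourier transform $\psi$ is supported in $[-1,1]$. Put $L=\log T$ and $\phi_L(s)=L\phi(Ls)$. For $0\le r\le2T$, apply the trace formula to
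$$h=\mathbf 1_{[-r,r]}*\phi_L,\qquad \hat h(t)=\frac{\sin rt}{\pi t}\,\psi(t/L).$$
We evaluate its terms one at a time.

*Eigenvalues above $\frac14$.* Their sum is the value at $r$ of the convolution of $\phi_L$ with the odd extension of $\mathcal N_X-\mathcal N_X(0)$.

*Eigenvalues at most $\frac14$.* There are $O(g)$ of them by (11). Each contributes at most $\int_{-L}^L\min(r,1/|t|)\,e^{|t|/2}dt\le C\sqrt T$.

*The identity term.* We have $0\le h\le1$ on $\mathbb R$, and $s\tanh\pi s-|s|$ is integrable. So this term is $(g-1)\,(s|s|*\phi_L)(r)+O(g)$.

*A geodesic in $\mathcal S$ of length $\ell$.* It contributes
$$\sum_{j\ge1}\frac{\sin(j\ell r)\,\psi(j\ell/L)}{\pi j\sinh(j\ell/2)}.$$
Replacing $\sinh(j\ell/2)$ by $j\ell/2$ costs at most $C\sum_jj^{-1}\min\big(j\ell,\frac1{j\ell}\big)\le C$. The result is exactly $\frac2{\pi\ell}\big(\operatorname{Cl}_2(\ell\,\cdot)*\phi_L\big)(r)$.

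*All other terms.* A term of total length $l\le L$ is $O(e^{-l/2})$. By the geodesic count, their sum is $O(ge^{L/2})$.

Together these give
$$(\mathcal E*\phi_L)(r)=O(g\sqrt T)\qquad(0\le r\le2T).\tag{12}$$

### Step 4. Removing the smoothing

Redefine $G$ outside $[0,3T]$ by continuing it as a constant on each side. It is then nondecreasing on $\mathbb R$ and bounded by $CgT^6$. By (8),
$$G(s)-Cg\le\mathcal E(s)+P_0(s)\le G(s+1/T)+Cg\qquad(0\le s\le2T).$$
For $|r-T|\le T/2$, multiply by $\phi_L(r-s)$ and integrate over $[0,2T]$. The omitted tails are $O(g)$, by (9), (11) and the rapid decay of $\phi$. Using (10) and (12), we obtain
$$(G*\phi_L)(r)=P_0(r)+O(gT/L)\qquad(|r-T|\le T/3).\tag{13}$$

The function $\phi$ is nonnegative and real analytic, so $\int_{-1}^1\phi>0$. Since $G$ is monotone, (10) and (13) give, for $|r-T|\le T/4$,
$$G(r+\tfrac1L)-G(r-\tfrac1L)\le C\big[(G*\phi_L)(r+\tfrac2L)-(G*\phi_L)(r-\tfrac2L)\big]\le CgT/L .$$
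Hence $|G(T-s)-G(T)|\le C(1+L|s|)\,gT/L$ for $|s|\le T/4$.

Integrate this against $\phi_L(s)$, use (9) for the tail, and apply (13). We find that both $G(T)$ and $G(T+1/T)$ equal $P_0(T)+O(gT/L)$. Now (8) gives $\mathcal E(T)=O(gT/\log T)$. ∎

## 5. Proof of Theorem 3

Here $a=-1$, so $x$ is arclength and $m=bd/2$. Write $k_\pm=k_\pm(\lambda_0)$. On the neck write $u=u_0+u_\perp$, where $u_0$ is the mean over $M$, and put $v=\operatorname{Vol}(M)^{1/2}\rho^mu_0$.

On $\pm t>0$ we use the two coordinates
$$y=c_\pm^{-1}\log(1/|t|),\qquad z=c_\pm^{-1}\log|t/\epsilon|,\qquad\text{so that}\quad y+z=c_\pm^{-1}\log(1/\epsilon).$$
We say that $v$ has *amplitudes* $\alpha,\alpha'\in\mathbb C^2$ in a coordinate $s$ if, on the two ends,
$$v=k_\pm^{-1/2}\big(\alpha_\pm e^{-ik_\pm s}+\alpha'_\pm e^{ik_\pm s}\big)+o(1)\qquad(s\to\infty).$$

The matrix $\Sigma$ is defined by $\alpha'=\Sigma\alpha$ for solutions of $-v''+qv=\lambda_0^2v$ on $\mathbb R$, with $s=z$. Since $q\to\tau_\pm$ exponentially, this is the usual unitary scattering matrix on the line.

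The matrix $S$ is defined by $\alpha'=S\alpha$ for solutions of $\Delta_{g_0}u=\lambda_0^2u$ with $u_\perp\in H^1$, with $s=y$. Step 2 below shows that $S$ is well defined and unitary.

The *index* of a Hermitian form is its number of negative eigenvalues. For a $2\times2$ unitary matrix $W$ without eigenvalue $-1$, put
$$B(W)=i(W-1)(W+1)^{-1}.$$
Let $\operatorname{Arg}W$ be the sum of the arguments, taken in $(-\pi,\pi)$, of its eigenvalues. The next lemma is a form of Souriau's formula for the Maslov index. It plays the same role as the counting formula for quantum graphs in [KS].

**Lemma 6.** If $1\notin\operatorname{spec}(W_1W_2)$, then $B(W_1)+B(W_2)$ is invertible, with index
$$2+\frac1{2\pi}\big(\operatorname{Arg}W_1+\operatorname{Arg}W_2-\Theta(W_1W_2)\big).$$

*Proof.* We have
$$B(W_1)+B(W_2)=2i(W_1+1)^{-1}(W_1W_2-1)(W_2+1)^{-1}.$$
So the hypothesis is equivalent to invertibility. Under this hypothesis the stated expression is continuous, and taking determinants shows that it is an integer.

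The map $B$ is a homeomorphism onto the Hermitian matrices. Deform $B(W_2)$ to $0$ while keeping the sum fixed. This reduces us to $W_2=1$, where the formula follows from $B(e^{i\theta})=-\tan(\theta/2)$. ∎

### Step 1. The outer form

We use the cut-off Laplacian of Lax–Phillips and Colin de Verdière, as in [Ji, Ju]. For large $y=(y_+,y_-)$, let $I_y$ be the interval between the cut points $t=\pm e^{-c_\pm y_\pm}$. Let $\mathcal H$ be the space of $H^1$ functions with the constant mode erased over $I_y$.

For $u\in\mathcal H$, let $\Gamma u\in\mathbb C^2$ consist of the values of $k_\pm^{1/2}v$ at the cut points, taken from outside $I_y$. Define
$$\mathfrak a(u)=\int\big(|\nabla u|^2-\lambda^2|u|^2\big)dV_{g_\epsilon}-\big[m\sigma|v|^2\big]_{\partial I_y},$$
with the gradient taken away from the cuts. By (7), the form of $\Delta_{g_\epsilon}-\lambda^2$ on $N$ is the sum of $\mathfrak a$ and the *inner form*
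$$\int_{I_y}\big(|v'|^2+(q-\lambda^2)|v|^2\big)dx,$$
subject to matching of $v$ at the cut points.

For Hermitian $B$, consider the form $\mathfrak a(u)+\langle B\Gamma u,\Gamma u\rangle$. We claim that *it has discrete spectrum, and each eigenvalue is jointly continuous in $(\epsilon,y,\lambda,B)$, including at $\epsilon=0$.*

Let $\epsilon\le\eta$ with $\eta$ small. On $|t|\le2\eta$ we have $u=u_\perp$. The Poincaré inequality on $M$ bounds its $L^2$-norm there by $C\eta^b\|\nabla u\|$. With Rellich's theorem, this shows that $\mathcal H\subset L^2$ is compact.

Take a cutoff $\chi(t/\eta)$ that is $0$ for $|t|\le\eta$ and $1$ for $|t|\ge2\eta$. Its gradient is uniformly bounded. Multiplication by it preserves $\Gamma u$, changes $\|u\|$ by $O(\eta^b)\|\nabla u\|$, and increases $\|\nabla u\|$ by at most a factor $1+O(\eta^b)$. The boundary terms are controlled by the one-dimensional trace inequality. So each min–max value is within $O(\eta^b)$ of the corresponding value for functions vanishing on $|t|\le\eta$, uniformly in $\epsilon\le\eta$.

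These latter values are continuous. Indeed, the metrics converge uniformly off $\{|t|<\eta\}$, and the cut points can be moved by a change of $t$ that is $C^1$-close to the identity. This proves the claim.

### Step 2. The index of the limiting outer form

Write $\mathfrak a^y$ for $\mathfrak a$ at $\epsilon=0$, $\lambda=\lambda_0$. Put $E_y=\operatorname{diag}(e^{ik_\pm y_\pm})$.

The elements of $\mathcal H$ that are $\mathfrak a^y$-orthogonal to $\ker\Gamma$ are exactly the truncations of solutions of $\Delta_{g_0}u=\lambda_0^2u$ with $u_\perp\in H^1$. To recover the solution, continue the constant mode by the equation $v''+k_\pm^2v=0$. For such $u$, integration by parts gives
$$\Gamma u=E_y^{-1}\alpha+E_y\alpha',\qquad \mathfrak a^y(u,\varphi)=\big\langle i(E_y\alpha'-E_y^{-1}\alpha),\Gamma\varphi\big\rangle.\tag{14}$$

Since $\mathfrak a^y(u,u)$ is real, $|\alpha'|=|\alpha|$. If $\alpha=0$, then $u\in L^2$, so $u=0$ by our assumption on $\lambda_0$. By (14), the form $\mathfrak a^y(u,\varphi)-i\langle\Gamma u,\Gamma\varphi\rangle$ equals $-2i\langle E_y^{-1}\alpha,\Gamma\varphi\rangle$ on solutions, so it has trivial kernel. It is a compact perturbation of the $H^1$ inner product, and hence is invertible. Thus every $\alpha$ occurs exactly once, and $S$ is well defined and unitary.

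Put $W_y=E_ySE_y$, and call $y$ *regular* if $-1\notin\operatorname{spec}W_y$. Regular $y$ are dense, since $\det(1+E_y^2S)$ is a trigonometric polynomial with constant term $1$.

For regular $y$, the form $\mathfrak a^y$ is nondegenerate on $\ker\Gamma$. Let $\iota(y)$ be its index there. By (14), on the orthogonal complement it equals $\langle B(W_y)\Gamma u,\Gamma u\rangle$. We claim that
$$\xi_1=\iota(y)+\frac{\operatorname{Arg}W_y}{2\pi}-\frac1\pi\sum_\pm k_\pm y_\pm\tag{15}$$
does not depend on the regular point $y$.

It suffices to compare $y$ with a regular $y'$ such that $\phi_\pm=k_\pm(y'_\pm-y_\pm)$ are positive and not in $\pi\mathbb Z$. The form $\mathfrak a^{y'}$ on $\ker\Gamma$ arises from $\mathfrak a^y$ by attaching two segments carrying the forms $\int(|v'|^2-k_\pm^2|v|^2)$, with Dirichlet conditions at their far ends.

These segments have Dirichlet index $\sum\lfloor\phi_\pm/\pi\rfloor$. On their solutions the form is $B(W')$, where $W'=-\operatorname{diag}(e^{2i\phi_\pm})$. Therefore
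$$\iota(y')=\iota(y)+\sum_\pm\lfloor\phi_\pm/\pi\rfloor+\operatorname{ind}\big(B(W_y)+B(W')\big).$$
The matrix $W_yW'$ is conjugate to $-W_{y'}$, so $\Theta(W_yW')=\operatorname{Arg}W_{y'}+2\pi$. Also
$$\sum_\pm\lfloor\phi_\pm/\pi\rfloor+\frac{\operatorname{Arg}W'}{2\pi}=\sum_\pm\frac{\phi_\pm}\pi-1.$$
Lemma 6 now proves the claim.

Let $W$ be unitary with $-1\notin\operatorname{spec}W$ and $1\notin\operatorname{spec}(W_yW)$. By (14), a null vector of $\mathfrak a^y+\langle B(W)\Gamma\cdot,\Gamma\cdot\rangle$ satisfies $(WW_y-1)E_y^{-1}\alpha=0$. So this form is nondegenerate. Its index is
$$\xi_1+\frac1\pi\sum_\pm k_\pm y_\pm+2+\frac{\operatorname{Arg}W-\Theta(W_yW)}{2\pi}.\tag{16}$$
For regular $y$ this follows from (15) and Lemma 6. It extends to the other $y$ by the continuity in Step 1.

### Step 3. The inner form

Choose $D=\operatorname{diag}(e^{i\zeta_\pm})$ such that $W=D\Sigma D$ does not have the eigenvalue $-1$. This is possible by the same trigonometric polynomial argument.

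Let $\epsilon\to0$ and $\lambda\to\lambda_0$. Choose the cut points so that
$$k_\pm(\lambda)z_\pm=\zeta_\pm+2\pi j_\pm,\qquad j_\pm\in\mathbb Z,$$
and so that $y_\pm=c_\pm^{-1}\log(1/\epsilon)-z_\pm$ stay in a fixed compact set of large values.

The potential $q$ converges exponentially at both ends. So normalized solutions of $-v''+qv=\lambda^2v$ differ from sinusoids in $z$ by $O(e^{-c|x|})$ in $C^1$, uniformly for $\lambda$ near $\lambda_0$. The coefficients of these sinusoids depend continuously on $\lambda$ and on the Cauchy data at $x=0$. Consequently the inner Dirichlet problem is eventually nondegenerate. On solutions, the inner form is $\langle B_\epsilon\Gamma v,\Gamma v\rangle$ with $B_\epsilon\to B(W)$.

The inner Dirichlet index is the number of interior zeros of the real solution that vanishes at the left cut point. After normalization, its Cauchy data at $0$ converge to those of a fixed solution $v_*$ with parameter $\lambda_0$. On the left, $v_*$ is asymptotic to $\sin(k_-z-\zeta_-)$. On the right, it is asymptotic to a nonzero multiple of $\sin(k_+z-\zeta')$. Here $\zeta'-\zeta_+\notin\pi\mathbb Z$, because $-1\notin\operatorname{spec}W$.

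Fix a large interval whose endpoints are extrema of these limiting sinusoids. Inside it, the number of zeros is eventually that of $v_*$. Outside it, the $C^1$ approximation gives one zero per half period. So the index is eventually $2j_++2j_-$ plus a fixed integer. We write it as
$$\frac1\pi\sum_\pm k_\pm(\lambda)z_\pm+\xi_2,\tag{17}$$
where $\xi_2$ does not depend on how $(\epsilon,\lambda)$ tends to $(0,\lambda_0)$.

### Step 4. Conclusion

Take any sequence $(\epsilon,\lambda)\to(0,\lambda_0)$ along which $\operatorname{dist}(1,\operatorname{spec}U)\ge\delta$. Pass to a subsequence with $y\to y^*$. Then $E\to DE_{y^*}$, so $U\to E_{y^*}WE_{y^*}S$. This limit is conjugate to $W_{y^*}W$ and does not have the eigenvalue $1$.

The number $\mathcal N_\epsilon(\lambda)$ is the sum of (17) and the number of nonpositive eigenvalues of $\mathfrak a+\langle B_\epsilon\Gamma\cdot,\Gamma\cdot\rangle$. By Step 1, the latter number is eventually (16) at $y^*$. Hence (4) holds up to an error $o(1)$, with
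$$\xi=\xi_1+\xi_2+1+\frac{\operatorname{Arg}W}{2\pi}.$$

We have $\det U=e^{2\pi i\beta(\lambda)\log(1/\epsilon)}\det(\Sigma S)$, so the error lies in a fixed coset of $\mathbb Z$. It therefore vanishes eventually, and $e^{2\pi i\xi}=\det(\Sigma S)$. Since the sequence was arbitrary, (4) follows. The next paragraph shows in particular that such sequences exist.

For the last assertion, note that
$$-i(\partial_\lambda U)U^{-1}=\Phi+(E\Sigma)\Phi(E\Sigma)^{-1},\qquad \Phi=\log(1/\epsilon)\operatorname{diag}\big(k_\pm'(\lambda)/c_\pm\big).$$
So near $\lambda_0$ both eigenphases of $U$ increase with $\lambda$, at a speed comparable to $\log(1/\epsilon)$. For small $\delta$ there are therefore points $\lambda_1<\lambda_0<\lambda_2$, within $C\delta/\log(1/\epsilon)$ of $\lambda_0$, at which $\operatorname{dist}(1,\operatorname{spec}U)\ge\delta$.

Apply (4) at these two points. Since $\mathcal N_\epsilon$ is monotone and $0\le\Theta<4\pi$, the limit superior in Theorem 3 is at most $1+C\delta$. Letting $\delta\to0$ completes the proof. ∎
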